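\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{problem}{Problem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\cT}{\mathcal T}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\allowdisplaybreaks[1]
\title[Sharp endpoint estimates for rough singular integrals]{Sharp weighted endpoint estimates for rough singular integrals}
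\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We settle the sharpness question for the weighted weak type $(1,1)$ estimate of Li, P\'erez, Rivera-R\'ios and Roncal for homogeneous singular integrals with bounded angular part. Over the weights with $[w]_{A_1}\le t$, the largest norm is comparable to $t^2$. Thus the logarithm in their bound can be removed, while the order $t\log t$ of smooth kernels fails by a power. For arbitrary weights, we show that the best constant in the endpoint Fefferman--Stein inequality with the Orlicz maximal operator $M_\Phi$ is comparable to $1+\int_1^\infty \mathrm du/\Phi(u)$. In particular, the inequality holds with $M^3$ and fails with $M^2$. The upper bounds hold for maximal truncations, and in each dimension $n\ge2$ one angular function gives all the lower bounds.
\end{abstract}
\maketitle

\section{Introduction}
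\subsection{Background and motivations}
A homogeneous singular integral with bounded angular part is of weak type $(1,1)$ with respect to every $A_1$ weight. The best available bound for its norm exceeds the bound for smooth kernels by a full power of the characteristic. We show that this power is necessary and that the accompanying logarithm is not. We also solve the corresponding problem for arbitrary weights.

Let $n\ge2$, and let $\cB$ be the set of measurable functions $\Omega$ on $S^{n-1}$ with $|\Omega|\le1$ and mean zero. For $\Omega\in\cB$ and $0<\rho<R<\infty$, put
\[
 T_\Omega^{\rho,R}f(x)=\int_{\rho<|y|<R}\frac{\Omega(y/|y|)}{|y|^n}f(x-y)\dd y,\qquad
 T_\Omega^*f=\sup_{0<\rho<R}|T_\Omega^{\rho,R}f|,
\]
and let $T_\Omega f$ be the limit as $\rho\to0$ and $R\to\infty$. The operators $T_\Omega$ and $T_\Omega^*$ are bounded on $L^p$ for $1<p<\infty$ \cite{CZ,DR}. After work of Christ \cite{Christ}, Christ and Rubio de Francia \cite{CR} and Hofmann \cite{Hofmann}, Seeger \cite{Seeger} proved that $T_\Omega$ is of weak type $(1,1)$ in all dimensions. The unweighted weak type $(1,1)$ of $T_\Omega^*$ was obtained recently by Lai \cite{Lai}.

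A weight is a nonnegative locally integrable function. Let $M$ be the Hardy--Littlewood maximal operator over axis-parallel cubes, let $M^k$ be its $k$th iterate, and set
\[
 [w]_{A_1}=\norm{Mw/w}_{L^\infty},\qquad
 [w]_{A_\infty}=\sup_Q\frac1{w(Q)}\int_QM(w\one_Q)\le[w]_{A_1}.
\]
By a Young function we mean a convex nondecreasing function $\Phi:[0,\infty)\to[0,\infty)$ with $\Phi(0)=0$ and $\Phi(1)=1$. Writing $\langle h\rangle_Q$ for the mean of $h$ over $Q$, define
\[
 \norm w_{\Phi,Q}=\inf\{\lambda>0:\langle\Phi(w/\lambda)\rangle_Q\le1\},\qquad
 M_\Phi w(x)=\sup_{Q\ni x}\norm w_{\Phi,Q}.
\]
For $\Phi(u)=u(1+\log^+u)^{k-1}$ one has $M_\Phi w\eqsim_{n,k}M^kw$ \cite{Perez95}. With $\norm h_{L^{1,\infty}(w)}=\sup_{\lambda>0}\lambda w(\{|h|>\lambda\})$, the endpoint Fefferman--Stein inequality for an operator $T$ is
\begin{equation}\label{eq:FS}
 \norm{Tf}_{L^{1,\infty}(w)}\le C\int_{\R^n}|f|\,M_\Phi w\dd x .
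\end{equation}
We denote by $\mathfrak C(T,\Phi)\in[0,\infty]$ the least $C$ for which \eqref{eq:FS} holds for all weights $w$ and all bounded compactly supported $f$.

Fefferman and Stein \cite{FS} proved \eqref{eq:FS} for $T=M$ and $\Phi(u)=u$. For Calder\'on--Zygmund operators this choice of $\Phi$ fails \cite{RT}, but P\'erez \cite{Perez94} proved \eqref{eq:FS} with $M^2w$, and even with $\Phi(u)\eqsim u(\log u)^\epsilon$ for large $u$. Domingo-Salazar, Lacey and Rey \cite{DLR} reached $u(\log\log u)^{1+\epsilon}$, and Caldarelli, Lerner and Ombrosi \cite{CLO} excluded $\Phi(u)=o(u\log\log u)$. For the same operators, Lerner, Ombrosi and P\'erez \cite{LOP} obtained
\begin{equation}\label{eq:smooth}
 \norm T_{L^1(w)\to L^{1,\infty}(w)}\lesssim_T[w]_{A_1}\log(e+[w]_{A_1}).
\end{equation}
Lerner, Nazarov and Ombrosi \cite{LNO} showed that \eqref{eq:smooth} is sharp for the Hilbert transform.

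\subsection{The original problem and the main results}
For rough kernels, the weak type $(1,1)$ with $A_1$ weights is due to Vargas \cite{Vargas} in the plane and to Fan and Sato \cite{FanSato} in general. Quantitative results for $p>1$ were developed in \cite{HRT,CCDO,DHL}. Li, P\'erez, Rivera-R\'ios and Roncal \cite{LPRR} proved the endpoint bound
\begin{equation}\label{eq:LPRR}
 \norm{T_\Omega}_{L^1(w)\to L^{1,\infty}(w)}\lesssim_n[w]_{A_1}[w]_{A_\infty}\log(e+[w]_{A_\infty})\qquad(\Omega\in\cB).
\end{equation}
They also showed that $T_\Omega$ maps $L^p(M^{\lfloor p\rfloor+1}w)$ into $L^p(w)$ for $1<p<\infty$, exactly as smooth operators do. Their results leave two questions open at $p=1$.

\begin{problem}\label{prob}
What is the order of growth of
\[
 \varphi(t)=\sup_{\Omega\in\cB}\ \sup_{[w]_{A_1}\le t}\norm{T_\Omega}_{L^1(w)\to L^{1,\infty}(w)}\,?
\]
For which $\Phi$ does \eqref{eq:FS} hold for all $T_\Omega$ with $\Omega\in\cB$? In particular, does P\'erez's inequality with $M^2w$ extend to these operators?
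\end{problem}

By \eqref{eq:LPRR}, $\varphi(t)\lesssim_n t^2\log(e+t)$. To our knowledge, this upper bound has not been improved, and no lower bound beyond the order in \eqref{eq:smooth} has been published. The next two theorems answer both questions. They use the same function $\Omega_0\in\cB$, which depends only on $n$ and takes two values.

\begin{theorem}[Sharp $A_1$ estimate]\label{thm:A1}
Let $n\ge2$. For all $\Omega\in\cB$ and $w\in A_1$,
\begin{equation}\label{eq:A1upper}
 \norm{T_\Omega^*}_{L^1(w)\to L^{1,\infty}(w)}\lesssim_n[w]_{A_1}[w]_{A_\infty}.
\end{equation}
There is $\Omega_0\in\cB$ such that, for all $t\ge1$, $\rho>0$ and $K\in\N$,
\begin{align}
 \sup_{[w]_{A_1}\le t}\norm{T_{\Omega_0}}_{L^1(w)\to L^{1,\infty}(w)}&\eqsim_nt^2,\label{eq:A1sharp}\\
 \sup_{[w]_{A_1}\le t}\norm{T_{\Omega_0}^{\rho,2^K\rho}}_{L^1(w)\to L^{1,\infty}(w)}&\eqsim_n\min\{Kt,t^2\}.\label{eq:Ksharp}
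\end{align}
In particular, $\varphi(t)\eqsim_nt^2$. For fixed $t$ and $\rho$, one periodic weight and one function give the lower bounds in \eqref{eq:A1sharp} and in \eqref{eq:Ksharp} for every $K$.
\end{theorem}

For a Young function $\Phi$, set
\[
 c_\Phi=\int_1^\infty\frac{\mathrm du}{\Phi(u)}\in(0,\infty].
\]

\begin{theorem}[Sharp Fefferman--Stein inequality]\label{thm:FS}
Let $n\ge2$. For every Young function $\Phi$,
\begin{equation}\label{eq:FSsharp}
 1+c_\Phi\lesssim_n\mathfrak C(T_{\Omega_0},\Phi)\le\sup_{\Omega\in\cB}\mathfrak C(T_\Omega^*,\Phi)\lesssim_n1+c_\Phi .
\end{equation}
Hence \eqref{eq:FS} holds for all $T_\Omega$, $\Omega\in\cB$, if and only if $c_\Phi<\infty$.
\end{theorem}

\begin{corollary}[Iterated and power maximal functions]\label{cor}
Let $k\in\N$. The inequality
\[
 \norm{T_\Omega f}_{L^{1,\infty}(w)}\lesssim_{n,k}\int_{\R^n}|f|\,M^kw\dd x
\]
holds for all $\Omega\in\cB$, $f$ and $w$ if and only if $k\ge3$. With $(M(w^r))^{1/r}$ in place of $M^kw$, where $1<r<\infty$, the best constant over $\Omega\in\cB$ is comparable to $r/(r-1)$. The same statements hold for $T_\Omega^*$.
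\end{corollary}

\begin{remark}[The mechanism and its sources]
Our lower bounds adapt the construction with which Cen and Lu \cite{CenLu} removed a logarithmic loss for the Christ--Goldberg maximal operator, refining examples of Lerner, Li, Ombrosi and Rivera-R\'ios \cite{LLOR}. We take two devices from it. The first is a periodic weight made of thin plateaux with harmonic tails, in which a plateau and its tail have comparable mass. The second is a single test function whose image has the same size on plateaux belonging to many different scales, so that their masses add in the weak norm.

We place the plateaux on a lattice and concentrate $\Omega_0$ near the directions that join them to the support of the test function. A plateau of radius $2^{-CN}$ then receives contributions of the same sign from $N$ scales. One value of $N$ gives Theorem~\ref{thm:A1}, and Theorem~\ref{thm:FS} uses all the values $N=2^m$ at once.

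The upper bounds rest on Seeger's estimate, as do those in \cite{FanSato,LPRR}. There it is combined with interpolation with change of measure. We apply it separately on each level set of the weight and sum all the remaining terms in $L^1(w)$. This avoids the logarithm in \eqref{eq:LPRR}.
\end{remark}

\subsection{Organization}
Section~\ref{sec:main} lists the auxiliary results and deduces the theorems from them. Section~\ref{sec:aux} contains the proofs of the auxiliary results, apart from Seeger's estimate, which we quote.

\subsection{Notation}
From now on, implicit constants depend only on $n$. Operator norms are computed on bounded compactly supported functions. We write $\sigma$ for normalized surface measure on $S^{n-1}$, $B(x,r)$ for an open ball, $\ell(Q)$ for the side length of a cube and $cQ$ for its concentric dilate. If $\ell(Q)$ is a power of two, we write $\ell(Q)=2^{i(Q)}$.

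Fix a smooth $\beta\ge0$ supported in $[1/2,2]$ with $\sum_{j\in\Z}\beta(2^{-j}r)=1$ for $r>0$. For $\Omega\in\cB$, let
\[
 H_j(x)=\frac{\Omega(x/|x|)}{|x|^n}\beta(2^{-j}|x|),\qquad
 \cT f=\sup_{j_1\le j_2}\Big|\sum_{j=j_1}^{j_2}H_j*f\Big|.
\]
Smooth and sharp truncations differ on a bounded number of dyadic shells, so
\begin{equation}\label{eq:compare}
 T_\Omega^*f\le\cT f+CMf,\qquad \cT f\le T_\Omega^*f+CMf.
\end{equation}

We use the $3^n$ dyadic lattices
\[
 \cD^a=\{2^i([0,1)^n+k+(-1)^ia):i\in\Z,\ k\in\Z^n\},\qquad a\in\{0,\tfrac13,\tfrac23\}^n.
\]
Cubes in $\cD^0$ are called dyadic. Every cube of side at most $2^{i-2}$ lies in a cube of side $2^i$ from some $\cD^a$. Every finite subfamily of $\cD^a$ is a translate of a family of dyadic cubes. For $k\in\Z^n$ and $j\ge0$, let $D_j(k)$ be the set of the $2^{nj}$ integer points in the dyadic cube of side $2^j$ containing $k$. Finally, put
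\[
 \zeta=(\tfrac12,\dots,\tfrac12),\qquad \Lambda=\Z^n+\zeta,\qquad \Psi(u)=u(1+\log^+u).
\]

\section{Proofs of the main results}\label{sec:main}
\subsection{Auxiliary lemmas}
The first three lemmas concern an arbitrary $\Omega\in\cB$. The remaining three statements describe the examples.

Let $\cQ$ be a family of pairwise disjoint dyadic cubes, or a translate of such a family, with $|\cQ|:=\sum_{Q\in\cQ}|Q|<\infty$. We call $(b_Q)_{Q\in\cQ}$ a \emph{system of height $\alpha$} if each $b_Q$ is supported in $Q$, has integral zero and satisfies $\norm{b_Q}_{L^1}\le\alpha|Q|$. For $s\ge4$, put $F_{Q,s}=H_{i(Q)+s}*b_Q$. Then
\begin{equation}\label{eq:size}
 |F_{Q,s}|\lesssim\alpha2^{-ns}\one_{2^{s+3}Q}.
\end{equation}

The following is the combination of the $L^2$ and $L^1$ estimates in \cite[Section~2]{Seeger}.

\begin{lemma}[Seeger]\label{lem:seeger}
There is $\delta=\delta(n)\in(0,1]$ with the following property. For every $\Omega\in\cB$, every finite system of height $\alpha$ and every $s\ge4$, one can write $\sum_{Q\in\cQ}F_{Q,s}=g_1+g_2$ with
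\[
 \norm{g_1}_{L^1}\lesssim\alpha2^{-\delta s}|\cQ|,\qquad
 \norm{g_2}_{L^2}^2\lesssim\alpha^22^{-\delta s}|\cQ|.
\]
\end{lemma}

\begin{lemma}[A maximal form of Seeger's estimate]\label{lem:max}
For a system of height $\alpha$ and $s\ge4$, let
\[
 S_s^{\cQ}=\sup_{j_1\le j_2}\Big|\sum_{Q\in\cQ:\ j_1\le i(Q)+s\le j_2}F_{Q,s}\Big|.
\]
Then $|\{S_s^{\cQ}>\tau\alpha\}|\lesssim\tau^{-2}s^32^{-\delta s}|\cQ|$ for $0<\tau\le1$.
\end{lemma}

\begin{lemma}[An estimate above the endpoint]\label{lem:good}
For every weight $w$ and every bounded compactly supported $g$,
\[
 \int_{\R^n}(\cT g)^{3/2}w\lesssim\int_{\R^n}|g|^{3/2}M_\Psi w.
\]
\end{lemma}

For $0<\varepsilon\le1/2$, define
\begin{equation}\label{eq:U}
 U_\varepsilon=\bigcup_{\kappa\in\Lambda}\Big\{\theta\in S^{n-1}:\Big|\theta-\frac\kappa{|\kappa|}\Big|<\frac\varepsilon{|\kappa|^3}\Big\},\qquad
 \Omega_\varepsilon=\one_{U_\varepsilon}-\sigma(U_\varepsilon)\in\cB.
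\end{equation}

\begin{lemma}[Lattice directions]\label{lem:dir}
We have $\sigma(U_\varepsilon)\lesssim\varepsilon$. Let $k\in\Z^n$, $j\ge0$, $y\in D_j(k)$ and $0<r\le\varepsilon4^{-j}/(8n)$. If $x\in B(k+\zeta,r)$ and $z\in B(y,r)$, then
\[
 \frac{x-z}{|x-z|}\in U_\varepsilon,\qquad \frac{\sqrt n}3<|x-z|<\sqrt n\Big(2^j-\frac13\Big).
\]
\end{lemma}

\begin{proposition}[A common test function for many scales]\label{prop:test}
Let $r_m=2^{-5\cdot2^m}$ and $B_m=B(0,r_m)$. There are $\varepsilon\in(0,1/2]$, $m_0\in\N$ and $c_0>0$, depending only on $n$, such that $\sigma(U_\varepsilon)\le1/2$,
\begin{equation}\label{eq:Bm}
 2^{-6n2^m}\le|B_m|\le1\qquad(m\ge m_0),
\end{equation}
and the following holds. For every integer $L\ge m_0$ there exist
\begin{itemize}
\item a finite nonempty set $Y\subset\Z^n$;
\item pairwise disjoint sets $X_m\subset\Lambda$, $m_0\le m\le L$, with $\#X_m=2^{m-1}\#Y$;
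\item a bounded real function $f$ vanishing outside $Y+B(0,1/8)$, with $\norm f_{L^1}\le2\#Y$,
\end{itemize}
for which the sets $E_m=X_m+B_m$ satisfy
\begin{equation}\label{eq:half}
 |\{x\in E_m:T_{\Omega_\varepsilon}f(x)>c_0\}|\ge\tfrac12|E_m|\qquad(m_0\le m\le L).
\end{equation}
\end{proposition}

We fix this $\varepsilon$ and set $\Omega_0=\Omega_\varepsilon$. In particular, $\Omega_0\ge1/2$ on $U_\varepsilon$.

\begin{proposition}[The periodic plateau weight]\label{prop:weight}
For $N\in\N$, let $r=\varepsilon4^{-N}/(8n)$, $d(x)=\dist(x,\Lambda)$ and
\begin{equation}\label{eq:weight}
 w_N(x)=\frac N{r^n}\one_{\{d<r\}}(x)+\frac1{(r+d(x))^n}.
\end{equation}
Then $[w_N]_{A_1}\le C_0N$, where $C_0\ge1$ depends only on $n$. Moreover, $w_N(B(\kappa,r))\gtrsim N$ for $\kappa\in\Lambda$, and $w_N\le2^n$ on $\Z^n+B(0,r)$.
\end{proposition}

\subsection{Upper bounds}
Put $\phi(u)=\Phi(u)/u$. By convexity, $\phi$ is nondecreasing, and $\phi\ge1$ on $[1,\infty)$. Jensen's inequality gives $\langle w\rangle_Q\le\norm w_{\Phi,Q}$. For $u\ge1$,
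\[
 \frac{\log u}{\phi(u)}\le\int_1^u\frac{\mathrm dv}{v\phi(v)}\le c_\Phi.
\]
Hence $\Psi\le1+(1+c_\Phi)\Phi$ on $[0,\infty)$, and the convexity of $\Psi$ yields
\begin{equation}\label{eq:Psi}
 M_\Psi w\le(2+c_\Phi)M_\Phi w.
\end{equation}

\begin{proof}[Upper bound in Theorem~\ref{thm:FS}]
Assume that $c_\Phi<\infty$. By monotone convergence, we may take $w$ bounded and not almost everywhere zero. By \eqref{eq:compare}, the Fefferman--Stein inequality for $M$ and homogeneity, it suffices to prove
\begin{equation}\label{eq:goal}
 w(\{\cT f>3\})\lesssim(1+c_\Phi)\int|f|M_\Phi w.
\end{equation}

\emph{The decomposition.}
Let $\cQ$ consist of the maximal dyadic cubes with $\langle|f|\rangle_Q>1$. Set $b_Q=(f-\langle f\rangle_Q)\one_Q$, $b=\sum_Qb_Q$ and $g=f-b$. The functions $b_Q$ form a system of height $2^{n+1}$, while $g$ has compact support and $|g|\le2^n$. Define
\[
 O=\bigcup_{Q\in\cQ}65Q,\qquad \mu_Q=\inf_QM_\Phi w\in(0,\infty).
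\]
Every cube $R\supseteq Q$ satisfies $\norm w_{\Phi,R}\le\mu_Q$. Therefore
\begin{equation}\label{eq:pack}
 w(O)\lesssim\sum_{Q\in\cQ}\mu_Q|Q|\le\int|f|M_\Phi w.
\end{equation}

\emph{The good function.}
Let $\widetilde w=w\one_{\R^n\setminus O}$. If a cube $R$ meets both $Q\in\cQ$ and $\R^n\setminus O$, then $Q\subset3R$. Since $\norm w_{\Psi,R}\le3^n\norm w_{\Psi,3R}$, it follows that $\sup_QM_\Psi\widetilde w\le3^n\inf_QM_\Psi w$. Also $\int_Q|g|\le\int_Q|f|$, and $g=f$ outside the cubes of $\cQ$. Lemma~\ref{lem:good} and \eqref{eq:Psi} now give
\begin{equation}\label{eq:goodpart}
 \widetilde w(\{\cT g>1\})\lesssim\int|g|M_\Psi\widetilde w\lesssim\int|f|M_\Psi w\lesssim(1+c_\Phi)\int|f|M_\Phi w.
\end{equation}

\emph{Splitting the bad function by the height of the weight.}
Outside $O$, the function $H_j*b_Q$ vanishes unless $j\ge i(Q)+4$. Put $\gamma=\delta/2$, and for $l\in\Z$ and $s\ge4$ let
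\[
 W_l=\{2^l\le w<2^{l+1}\},\qquad \cQ_{l,s}=\{Q\in\cQ:2^l\le2^{\gamma s}\mu_Q\}.
\]
If $x\in W_l$ and $Q\notin\cQ_{l,s}$, then $w(x)>2^{\gamma s}\mu_Q$. Consequently,
\begin{equation}\label{eq:split}
 \cT b\le V+\sum_{s\ge4}S_s^{\cQ_{l,s}}\quad\text{on }W_l\setminus O,\qquad
 V=\sum_{Q\in\cQ}\sum_{s\ge4}|F_{Q,s}|\one_{\{w>2^{\gamma s}\mu_Q\}}.
\end{equation}

\emph{Large values of the weight.}
On the set $\{w>2^{\gamma s}\mu_Q\}$ we have
\[
 w\le\frac{\mu_Q}{\phi(2^{\gamma s})}\,\Phi(w/\mu_Q).
\]
The mean of $\Phi(w/\mu_Q)$ over $2^{s+3}Q$ is at most one. By \eqref{eq:size},
\[
 \int Vw\lesssim\sum_{Q\in\cQ}\mu_Q|Q|\sum_{s\ge4}\frac1{\phi(2^{\gamma s})}.
\]
The last sum is at most $\int_0^\infty\phi(2^{\gamma s})^{-1}\dd s=c_\Phi/(\gamma\log2)$. Chebyshev's inequality gives
\begin{equation}\label{eq:large}
 w(\{V>1\})\lesssim c_\Phi\sum_{Q\in\cQ}\mu_Q|Q|.
\end{equation}

\emph{Small values of the weight.}
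Since $\sum_{s\ge4}s^{-2}<1$, Lemma~\ref{lem:max}, applied to each family $\cQ_{l,s}$, gives
\begin{align*}
 \sum_{l\in\Z}w\Big(W_l\cap\Big\{\sum_{s\ge4}S_s^{\cQ_{l,s}}>1\Big\}\Big)
 &\le\sum_{s\ge4}\sum_{l\in\Z}2^{l+1}\big|\{S_s^{\cQ_{l,s}}>s^{-2}\}\big|\\
 &\lesssim\sum_{s\ge4}s^72^{-\delta s}\sum_{Q\in\cQ}|Q|\sum_{l:\ 2^l\le2^{\gamma s}\mu_Q}2^l\\
 &\lesssim\sum_{s\ge4}s^72^{-\delta s/2}\sum_{Q\in\cQ}\mu_Q|Q|
 \lesssim\sum_{Q\in\cQ}\mu_Q|Q|.
\end{align*}
The sets $W_l$ cover $\{w>0\}$. This estimate and \eqref{eq:pack}--\eqref{eq:large} therefore prove \eqref{eq:goal}.
\end{proof}

\begin{proof}[Upper bounds in Theorem~\ref{thm:A1}]
We use the sharp reverse H\"older inequality of Hyt\"onen and P\'erez \cite{HP}. It provides a dimensional constant $\tau_n$ such that $\langle w^r\rangle_Q^{1/r}\le2\langle w\rangle_Q$ for all cubes, where $r=1+(\tau_n[w]_{A_\infty})^{-1}$. For $\Phi(u)=u^r$, this gives
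\[
 c_\Phi=\tau_n[w]_{A_\infty},\qquad M_\Phi w\le2Mw\le2[w]_{A_1}w.
\]
Thus \eqref{eq:A1upper} follows from the upper bound in \eqref{eq:FSsharp}. It implies the bound $t^2$ in both \eqref{eq:A1sharp} and \eqref{eq:Ksharp}. Splitting the kernel into $K$ dyadic shells and using Fubini's theorem, we also have
\[
 \int|T_\Omega^{\rho,2^K\rho}f|\,w\lesssim K\int|f|Mw\le K[w]_{A_1}\int|f|w.
\]
This is the remaining bound in \eqref{eq:Ksharp}.
\end{proof}

\subsection{Sharp lower bounds for \texorpdfstring{$A_1$}{A1} weights}
\begin{proof}[Lower bounds in Theorem~\ref{thm:A1}]
By dilation, we may assume that $\rho=\sqrt n/3$. Let $N\in\N$, and take $r$ and $w_N$ from Proposition~\ref{prop:weight}. Define
\[
 Y=D_N(0),\qquad f_N=\sum_{y\in Y}\frac{\one_{B(y,r)}}{|B(0,r)|},\qquad E=Y+\zeta+B(0,r).
\]
Then
\begin{equation}\label{eq:masses}
 \int f_Nw_N\le2^n\#Y,\qquad w_N(E)\gtrsim N\#Y.
\end{equation}

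Fix $k\in Y$ and $x\in B(k+\zeta,r)$. Since $Y=D_N(k)$, Lemma~\ref{lem:dir} shows that
\[
 \Omega_0\Big(\frac{x-z}{|x-z|}\Big)\ge\frac12,\qquad |x-z|>\rho\qquad\text{whenever }f_N(z)\ne0.
\]
Every point of $Y$ therefore makes a nonnegative contribution to $T_{\Omega_0}^{\rho,2^K\rho}f_N(x)$.

The ball $B(k,r)$ lies within distance $2\rho$ of $x$, so its contribution is $\gtrsim1$ for every $K\ge1$. Now let $1\le j\le\min\{N,K-2\}$. The set $D_j(k)\setminus D_{j-1}(k)$ has $(1-2^{-n})2^{nj}$ points. Their balls lie within distance $\sqrt n\,2^j<2^K\rho$ of $x$, so together they also contribute $\gtrsim1$. Hence
\begin{equation}\label{eq:coherent}
 T_{\Omega_0}^{\rho,2^K\rho}f_N\gtrsim\min\{K,N\},\qquad T_{\Omega_0}f_N\gtrsim N\qquad\text{on }E.
\end{equation}
Combining \eqref{eq:masses} and \eqref{eq:coherent},
\[
 \frac{\norm{T_{\Omega_0}^{\rho,2^K\rho}f_N}_{L^{1,\infty}(w_N)}}{\norm{f_N}_{L^1(w_N)}}\gtrsim N\min\{K,N\},\qquad
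 \frac{\norm{T_{\Omega_0}f_N}_{L^{1,\infty}(w_N)}}{\norm{f_N}_{L^1(w_N)}}\gtrsim N^2.
\]
If $t\ge C_0$, take $N=\lfloor t/C_0\rfloor$. Then $[w_N]_{A_1}\le t$ and $N\eqsim t$, as required. If $1\le t<C_0$, use $w=1$ and the function $f_1$. In that case $|E|\eqsim\norm{f_1}_{L^1}\eqsim1$, and \eqref{eq:coherent} shows that all the norms are $\gtrsim1$.
\end{proof}

\subsection{Sharp lower bounds for arbitrary weights}
\begin{proof}[Lower bound in Theorem~\ref{thm:FS}]
Since $M_\Phi1=1$, the last example gives
\begin{equation}\label{eq:one}
 \mathfrak C(T_{\Omega_0},\Phi)\gtrsim1.
\end{equation}
Let $L\ge m_0$, and take $Y$, $X_m$, $E_m$ and $f$ from Proposition~\ref{prop:test}.

\emph{The heights of the plateaux.}
Choose $h_m\ge1$ with $\Phi(h_m)=|B_m|^{-1}$, and set
\[
 w=\sum_{m=m_0}^Lh_m\one_{E_m}.
\]
The sets $X_m$ are disjoint and $r_m\le1/8$. Thus $w$ is carried by disjoint balls with distinct centers in $\Lambda$, and $\Phi(w)$ has integral one over each ball. These balls are at distance greater than $1/4$ from $\supp f$. A cube $R$ meeting both $\supp f$ and one of the balls has $\ell(R)\gtrsim1$, so it meets $\lesssim|R|$ of the balls. Hence $\langle\Phi(w)\rangle_R\lesssim1$, and convexity gives $M_\Phi w\lesssim1$ on $\supp f$. Therefore
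\begin{equation}\label{eq:input}
 \int|f|M_\Phi w\lesssim\#Y.
\end{equation}

\emph{Adding the scales at one level.}
Put $u_m=2^{6n2^m}$. By \eqref{eq:Bm}, $h_m\le\Phi(h_m)\le u_m$, and so
\[
 h_m|B_m|=\frac1{\phi(h_m)}\ge\frac1{\phi(u_m)}.
\]
On the other hand,
\[
 \int_{u_m}^{u_{m+1}}\frac{\mathrm du}{\Phi(u)}\le\frac{\log(u_{m+1}/u_m)}{\phi(u_m)}\lesssim\frac{2^m}{\phi(u_m)}.
\]
The threshold $c_0$ in \eqref{eq:half} is the same for all $m$. Since $|E_m|=2^{m-1}|B_m|\#Y$, we obtain
\[
 w(\{T_{\Omega_0}f>c_0\})\ge\frac12\sum_{m=m_0}^Lh_m|E_m|
 \gtrsim\#Y\int_{u_{m_0}}^{u_{L+1}}\frac{\mathrm du}{\Phi(u)}.
\]
Compare this with \eqref{eq:input} and let $L\to\infty$. This gives
\[
 \mathfrak C(T_{\Omega_0},\Phi)\gtrsim\int_{u_{m_0}}^\infty\frac{\mathrm du}{\Phi(u)}\ge c_\Phi-\log u_{m_0}.
\]
As $u_{m_0}$ depends only on $n$, this and \eqref{eq:one} prove the first inequality in \eqref{eq:FSsharp}. The middle inequality follows from $|T_{\Omega_0}f|\le T_{\Omega_0}^*f$.
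\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
For $\Phi(u)=u(1+\log^+u)^{k-1}$ we have $c_\Phi=\int_0^\infty(1+v)^{1-k}\dd v$, which is finite exactly when $k\ge3$. For $\Phi(u)=u^r$ we have $1+c_\Phi=r/(r-1)$. Theorem~\ref{thm:FS} applies in both cases.
\end{proof}

\section{Proofs of the auxiliary lemmas}\label{sec:aux}
\subsection{Maximal truncations of the bad function}
The next proof is a Rademacher--Menshov argument in which cubes are ordered by generation. This idea was used for maximal truncations by Krause and Lacey \cite{KL}, and for rough homogeneous kernels by Lai \cite{Lai}.

\begin{proof}[Proof of Lemma~\ref{lem:max}]
For fixed $j_1,j_2$, the sum defining $S_s^{\cQ}$ converges absolutely at every point. By Fatou's lemma, we may assume that $\cQ$ is finite. Lemma~\ref{lem:seeger} applies to every subfamily $\cQ'\subseteq\cQ$. With Chebyshev's inequality it gives
\begin{equation}\label{eq:sub}
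 \Big|\Big\{\Big|\sum_{Q\in\cQ'}F_{Q,s}\Big|>\tau\alpha\Big\}\Big|\lesssim\tau^{-2}2^{-\delta s}|\cQ'|\qquad(0<\tau\le1).
\end{equation}

For each $Q$, choose a cube $R(Q)\supseteq2^{s+3}Q$ of side $2^{s+5}\ell(Q)$ in one of the lattices $\cD^a$. After splitting $\cQ$ into $3^n$ parts, we may assume that the lattice is the same for all $Q$. Let $\mathcal R$ be the set of distinct cubes $R(Q)$. The generation of $R\in\mathcal R$ is the number of members of $\mathcal R$ containing $R$. Let $G_l$ be the sum of $F_{Q,s}$ over the cubes $Q$ for which $R(Q)$ has generation $l$.

The members of $\mathcal R$ containing a point $x$ form a chain $R_1\supsetneq R_2\supsetneq\cdots$, and $R_l$ has generation $l$. Moreover, $F_{Q,s}$ vanishes outside $R(Q)$, and $\ell(R(Q))$ is a fixed multiple of $\ell(Q)$. Each sum in the definition of $S_s^{\cQ}(x)$ therefore equals $\sum_{l\in I}G_l(x)$ for some interval $I$ of integers between one and the length of the chain.

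Put $q=(n+1)s$ and $Z=\{\sum_{R\in\mathcal R}\one_R>2^q\}$. Then
\[
 |Z|\le2^{-q}\sum_{R\in\mathcal R}|R|\lesssim2^{-s}|\cQ|.
\]
For $0\le e\le q$, partition $\{1,\dots,2^q\}$ into consecutive blocks of length $2^e$. Every interval $I\subseteq\{1,\dots,2^q\}$ is a disjoint union of at most $2(q+1)$ such blocks. Hence, if $x\notin Z$ and $S_s^{\cQ}(x)>\tau\alpha$, some block $J$ satisfies
\[
 \Big|\sum_{l\in J}G_l(x)\Big|>\frac{\tau\alpha}{2(q+1)}.
\]
Apply \eqref{eq:sub} to the subfamily associated with each block. Every $Q$ belongs to at most $q+1$ of these subfamilies. Summing over the blocks gives
\[
 |\{S_s^{\cQ}>\tau\alpha\}\setminus Z|\lesssim(q+1)^3\tau^{-2}2^{-\delta s}|\cQ|.
\]
Since $\delta\le1$, adding $|Z|$ finishes the proof.
\end{proof}

\subsection{The estimate above the endpoint}
For $T_\Omega$ in place of $\cT$, Lemma~\ref{lem:good} is contained in \cite{LPRR}. To treat maximal truncations, we use Seeger's estimate in dual form, as in \cite{CCDO}, together with two published results. Set $r=9/8$ in this subsection. A family $\mathcal S$ of cubes is sparse if there are pairwise disjoint measurable sets $E_Q\subset Q$ with $|E_Q|\ge\eta|Q|$, where $\eta>0$ depends only on $n$. Write
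\[
 \mathcal A_{\mathcal S}g=\sum_{Q\in\mathcal S}\langle|g|^r\rangle_Q^{1/r}\one_Q.
\]

The first result is due to Lerner and Ombrosi \cite[Theorem~1.1]{LO}. Suppose that a sublinear operator $T$ and the operator
\[
 \mathcal M_T^\#g(x)=\sup_{Q\ni x}\ \operatorname*{ess\,sup}_{z,z'\in Q}\big|T(g\one_{\R^n\setminus3Q})(z)-T(g\one_{\R^n\setminus3Q})(z')\big|
\]
are both of weak type $(r,r)$. Then, for each compactly supported $g\in L^r$, there is a sparse family $\mathcal S$ with $|Tg|\le C\mathcal A_{\mathcal S}g$ almost everywhere. The constant depends only on $n$ and the two weak norms.

The second result is the case $p=3/2$ of Beltran's estimate \cite[Theorem~4.1]{Beltran}; see also \cite[Proposition~3.1]{FA}. For every sparse family and every weight,
\begin{equation}\label{eq:Beltran}
 \int(\mathcal A_{\mathcal S}g)^{3/2}w\lesssim\int|g|^{3/2}M_\Psi w.
\end{equation}
Its hypotheses hold because $r<(p+1)/2$, the function $\Psi$ is doubling, and $\int_1^\infty(u/\Psi(u))^2\dd u/u<\infty$.

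\begin{proof}[Proof of Lemma~\ref{lem:good}]
By \eqref{eq:compare} and \cite{CZ,DR}, $\cT$ is bounded on $L^r$, uniformly in $\Omega\in\cB$. In view of the two results above, it suffices to prove the same for $\mathcal M_{\cT}^\#$. For $s\ge4$ and each lattice $\cD^a$, define
\[
 \mathcal O_s^ag(x)=\sup_{x\in Q\in\cD^a}\ \sup_{z,z'\in Q}\big|H_{i(Q)+s}*g(z)-H_{i(Q)+s}*g(z')\big|.
\]
The convolutions here are continuous functions. The operator $\mathcal O_s^a$ is sublinear, and $\mathcal O_s^ag\lesssim Mg$.

\emph{Reduction to oscillations.}
Let $x\in Q$, where $2^{i-3}<\ell(Q)\le2^{i-2}$, and let $h=g\one_{\R^n\setminus3Q}$. For $z,z'\in Q$,
\[
 |\cT h(z)-\cT h(z')|\le\sum_{j\in\Z}|H_j*h(z)-H_j*h(z')|.
\]
The terms with $j\le i-4$ vanish. Each term with $i-4<j<i+n+3$ is $\lesssim Mg(x)$. For $j\ge i+n+3$ we have $H_j*h=H_j*g$ on $Q$. Since $Q$ lies in a cube of side $2^i$ from some $\cD^a$,
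\begin{equation}\label{eq:osc}
 \mathcal M_{\cT}^\#g\lesssim Mg+\sum_a\sum_{s\ge4}\mathcal O_s^ag.
\end{equation}

\emph{Decay of the oscillations.}
Let $g\in L^2$ and $\lambda>0$. Put $\lambda_s=c\lambda2^{\delta s}$, where $c>0$ is a dimensional constant chosen below, and let $g_0=g\one_{\{|g|\le\lambda_s\}}$. The weak type $(1,1)$ of $M$ gives
\begin{equation}\label{eq:high}
 |\{\mathcal O_s^a(g-g_0)>\lambda\}|\lesssim\frac1\lambda\int_{\{|g|>\lambda_s\}}|g|\le\frac{\norm g_{L^2}^2}{\lambda\lambda_s}.
\end{equation}

The set $\{\mathcal O_s^ag_0>\lambda\}$ is the union of the cubes $Q\in\cD^a$ on which $H_{i(Q)+s}*g_0$ has oscillation greater than $\lambda$. Its measure is the supremum of $|\cQ|$ over finite disjoint families $\cQ$ of such cubes. Fix one such family. By continuity, each $Q\in\cQ$ contains two small balls over which the means of $H_{i(Q)+s}*g_0$ differ by more than $\lambda$. Let $b_Q$ be $|Q|$ times the difference of their normalized indicators, multiplied by a suitable unimodular constant. We obtain a system of height $2$ with
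\[
 \int b_Q\,(H_{i(Q)+s}*g_0)\ge\lambda|Q|.
\]
Sum over $Q$, move the convolutions onto the functions $b_Q$, and apply Lemma~\ref{lem:seeger} to $\Omega(-\,\cdot)\in\cB$. This gives
\[
 \lambda|\cQ|\le C\lambda_s2^{-\delta s}|\cQ|+C2^{-\delta s/2}|\cQ|^{1/2}\norm g_{L^2}.
\]
With $c=1/(2C)$, the first term on the right is absorbed, and $|\cQ|\lesssim2^{-\delta s}\lambda^{-2}\norm g_{L^2}^2$. Together with \eqref{eq:high}, this proves
\[
 \norm{\mathcal O_s^a}_{L^2\to L^{2,\infty}}\lesssim2^{-\delta s/2}.
\]
The weak $(1,1)$ norm of $\mathcal O_s^a$ is bounded uniformly in $s$. Marcinkiewicz interpolation therefore gives $\norm{\mathcal O_s^a}_{L^r\to L^r}\lesssim2^{-\delta s/9}$. Summing in \eqref{eq:osc} shows that $\mathcal M_{\cT}^\#$ is bounded on $L^r$.
\end{proof}

\subsection{Lattice directions}
\begin{proof}[Proof of Lemma~\ref{lem:dir}]
Since $3(n-1)>n$,
\[
 \sigma(U_\varepsilon)\lesssim\varepsilon^{n-1}\sum_{\kappa\in\Lambda}|\kappa|^{-3(n-1)}\lesssim\varepsilon.
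\]
Let $\kappa=k-y+\zeta\in\Lambda$. The absolute value of each coordinate of $\kappa$ lies between $1/2$ and $2^j-1/2$. Also $|x-z-\kappa|<2r<\sqrt n/6$. These two facts give the bounds for $|x-z|$. Finally, $|\kappa|^2\le n4^j$ implies $4r\le\varepsilon/(2|\kappa|^2)$. Hence
\[
 \Big|\frac{x-z}{|x-z|}-\frac\kappa{|\kappa|}\Big|\le\frac{2|x-z-\kappa|}{|\kappa|}\le\frac{4r}{|\kappa|}<\frac\varepsilon{|\kappa|^3}.\qedhere
\]
\end{proof}

\subsection{The common test function}
\begin{proof}[Proof of Proposition~\ref{prop:test}]
We fix $\varepsilon$ and $m_0$ at the end of the proof; no implicit constant depends on them. We require from the start that $m_0$ be large enough for \eqref{eq:Bm} and for
\begin{equation}\label{eq:m0}
 2^{-2^{m_0}}\le\varepsilon/(8n).
\end{equation}

\emph{The source and target sets.}
For $0\le m\le L$, let $Y_m$ be the set of $k\in D_{2^{L+1}}(0)$ whose first coordinate has binary digit zero in each of the positions $2^{m+1},2^{m+2},\dots,2^L$. Here position $i$ carries the coefficient of $2^i$, and no condition is imposed when $m=L$. Then $Y_0\subset Y_1\subset\dots\subset Y_L$ and $\#Y_m=2^m\#Y_0$. Set
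\[
 Y=Y_0,\qquad X_m=(Y_m\setminus Y_{m-1})+\zeta.
\]
The sets $X_m$ are disjoint, and $\#X_m=2^{m-1}\#Y$.

Let $k\in Y_m$ and $2^m<j\le2^{m+1}$. As $y$ ranges over $D_j(k)$, the digits of its first coordinate in positions $2^1,\dots,2^m$ are free. Those in positions $2^{m+1},\dots,2^L$ agree with the digits of $k$ and so vanish. Therefore
\begin{equation}\label{eq:density}
 \#(Y\cap D_j(k))=2^{nj-m}.
\end{equation}
Define
\[
 f=f^+-f^-,\qquad
 f^+=\sum_{y\in Y}\frac{\one_{B(y,r_L)}}{|B_L|},\qquad
 f^-=\sum_{y\in Y}\frac{\one_{B(y,1/8)}}{|B(0,1/8)|}.
\]
The restrictions of $f$ to the cubes $y+[-1/2,1/2)^n$, $y\in Y$, form a system of height $2$.

\emph{Splitting the operator.}
Take $\Omega=\Omega_\varepsilon$, and write $H_j=P_j-\sigma(U_\varepsilon)I_j$, where
\[
 I_j(x)=|x|^{-n}\beta(2^{-j}|x|),\qquad P_j(x)=\one_{U_\varepsilon}(x/|x|)I_j(x).
\]
Fix $m_0\le m\le L$, and put $J=\lceil14n/\delta\rceil2^m$. The distance from $E_m$ to $\supp f$ exceeds $1/4$, so only the indices $j\ge-2$ contribute on $E_m$. Discarding the nonnegative terms $\sigma(U_\varepsilon)I_j*f^-$, we get
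\begin{equation}\label{eq:mainerror}
 T_{\Omega_\varepsilon}f\ge\sum_{j=-2}^JP_j*f^+-e_1-e_2\qquad\text{on }E_m,
\end{equation}
where
\[
 e_1=\sum_{j=-2}^J\big(P_j*f^-+\sigma(U_\varepsilon)I_j*f^+\big),\qquad
 e_2=\sum_{j>J}|H_j*f|.
\]

\emph{The main term.}
Let $x\in B(k+\zeta,r_m)$ with $k\in Y_m\setminus Y_{m-1}$. By \eqref{eq:m0}, Lemma~\ref{lem:dir} applies with radius $r_m\ge r_L$ and every $j\le2^{m+1}$. Suppose that $y\in D_j(k)$ for such a $j$, and that $z\in B(y,r_L)$. Then $x-z$ has direction in $U_\varepsilon$ and length in $(1/4,\sqrt n\,2^j)$, where $\sqrt n\,2^j\le2^J$. It follows that
\[
 \sum_{i=-2}^JP_i(x-z)=|x-z|^{-n}\ge(\sqrt n\,2^j)^{-n}.
\]
For $2^m+2\le j\le2^{m+1}$, \eqref{eq:density} shows that $D_j(k)\setminus D_{j-1}(k)$ contains $(1-2^{-n})2^{nj-m}$ points of $Y$. There are $2^m-1\ge2^{m-1}$ such indices $j$. Hence
\begin{equation}\label{eq:mainterm}
 \sum_{j=-2}^JP_j*f^+\ge\frac38n^{-n/2}=:3c_0\qquad\text{on }E_m.
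\end{equation}

\emph{The near error.}
A ball of radius $1/8$ meets at most one component of $E_m$. By Fubini's theorem,
\[
 \int_{E_m}P_j*f^-=\sum_{y\in Y}\int P_j(v)\frac{|E_m\cap B(y+v,1/8)|}{|B(0,1/8)|}\dd v
 \lesssim\sigma(U_\varepsilon)|B_m|\#Y.
\]
For $j\ge-2$, a ball of radius $2^{j+1}$ meets $\lesssim2^{nj}$ components of $E_m$. Since $I_j\lesssim2^{-nj}$,
\[
 \int_{E_m}I_j*f^+\lesssim|B_m|\#Y.
\]
There are $J+3\lesssim2^m$ indices, and $|E_m|=2^{m-1}|B_m|\#Y$. Thus Lemma~\ref{lem:dir} gives
\begin{equation}\label{eq:near}
 \int_{E_m}e_1\lesssim\varepsilon|E_m|.
\end{equation}

\emph{The far error.}
For $j>J$, apply Lemma~\ref{lem:seeger} to the unit cubes above, with $s=j$. By the Cauchy--Schwarz inequality,
\[
 \int_{E_m}|H_j*f|\lesssim2^{-\delta j}\#Y+2^{-\delta j/2}(|E_m|\#Y)^{1/2}\lesssim2^{-\delta j/2}\frac{|E_m|}{|B_m|}.
\]
The last step uses $\#Y\le|E_m|/|B_m|$ and $|B_m|\le1$. Since $\delta J/2\ge7n2^m$, \eqref{eq:Bm} yields
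\begin{equation}\label{eq:far}
 \int_{E_m}e_2\lesssim2^{-n2^m}|E_m|.
\end{equation}

\emph{Choice of the constants.}
By \eqref{eq:m0}, \eqref{eq:near} and \eqref{eq:far},
\[
 \int_{E_m}(e_1+e_2)\le C\varepsilon|E_m|,
\]
where $C$ depends only on $n$. Choose $\varepsilon$ so that $C\varepsilon\le c_0/2$ and $\sigma(U_\varepsilon)\le1/2$. Then choose $m_0$ as required at the start. By Chebyshev's inequality, $e_1+e_2\le c_0$ on at least half of $E_m$. On that set, \eqref{eq:mainerror} and \eqref{eq:mainterm} give $T_{\Omega_\varepsilon}f\ge2c_0$. This proves \eqref{eq:half}.
\end{proof}

\subsection{The characteristic of the plateau weight}
\begin{proof}[Proof of Proposition~\ref{prop:weight}]
The first term in \eqref{eq:weight} gives $w_N(B(\kappa,r))\gtrsim N$. On $\Z^n+B(0,r)$ we have $d\ge1/2$, so $w_N\le2^n$ there.

Let $v=(r+d)^{-n}$. Then $1\lesssim v\le w_N\lesssim Nv$. On each unit cube centered at a point of $\Lambda$, the plateau has mass $\eqsim N$ and the tail has mass $\lesssim\log(1/r)\lesssim N$. Fix $x$ and a cube $Q\ni x$ of side $\ell$.

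If $\sqrt n\,\ell\le(r+d(x))/2$, then $v\eqsim v(x)$ on $Q$, because $d$ is $1$-Lipschitz. In this case $\langle w_N\rangle_Q\lesssim Nv(x)$.

Otherwise, $\ell^{-n}\lesssim v(x)$. The cube $Q$ meets $\lesssim(1+\ell)^n$ of the unit cubes above, and therefore
\[
 \langle w_N\rangle_Q\lesssim N(1+\ell^{-n})\lesssim Nv(x).
\]
In both cases $\langle w_N\rangle_Q\lesssim Nw_N(x)$. Hence $[w_N]_{A_1}\lesssim N$.
\end{proof}

\end{document}
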